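# Efficient estimation of total variation, Bayes risk and all φ-divergences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of divergences between two unknown $\beta$-smooth densities on $\mathbb R^d$ when the generating function need not be smooth. The leading case is the total variation distance, or equivalently the Bayes error. The densities may approach zero and have unbounded support, and their likelihood ratio is assumed non-degenerate in an integrated sense. We show that the minimax rate is $N^{-\rho+o(1)}$, where $N$ is the smaller sample size,
$$\rho=\min\Bigl\{\frac12,\ \lambda,\ \frac{4\beta}{4\beta+d+1},\ \frac{\beta(\beta+1)}{2\beta+d}\Bigr\},$$
and $\lambda$ is an integrability index. If $\lambda>1/2$ and $\beta>\max\{(d+1)/4,\sqrt{d/2}\}$, then a single estimator recovers the whole Bayes risk curve as accurately as an oracle that knows every Bayes classifier. This yields efficient estimators and simultaneous confidence intervals for φ-divergences with no smoothness assumption on φ. Neither threshold can be lowered.

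## 1. Introduction

Let $X_1,\dots,X_m$ and $Y_1,\dots,Y_n$ be independent samples from densities $f$ and $g$ on $\mathbb R^d$ with a common support, and let $N:=m\wedge n$. We wish to estimate
$$D_\varphi=D_\varphi(f,g):=\int f\,\varphi(g/f),$$
where $\varphi:(0,\infty)\to\mathbb R$ is convex and $\varphi(1)=0$. The divergence with the most direct statistical meaning is the total variation distance $\mathrm{TV}(f,g):=\int(f-g)_+$. It equals $1-2R(1/2)$, where
$$R(t):=\int\min\{tf,(1-t)g\},\qquad t\in[0,1],$$
is the smallest error probability of a classifier under class probabilities $t$ and $1-t$. The curve $R$ determines the experiment $(f,g)$ up to equivalence (Torgersen, 1991), and every $D_\varphi$ is a mixture of its values (Liese and Vajda, 2006). Attempts to estimate it go back to Cover and Hart (1967), and no rate is possible without assumptions (Antos, Devroye and Györfi, 1999).

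Smooth integral functionals are well understood. For densities bounded away from zero, the parametric rate holds from smoothness $d/4$ onwards (Bickel and Ritov, 1988; Birgé and Massart, 1995; Laurent, 1996; Krishnamurthy et al., 2014). Berrett and Samworth (2023) replaced the lower bound on the densities by an integrability condition. They proved that weighted nearest neighbour estimators are efficient when the smoothness $\beta$ exceeds $d/2$, or $d/4$ if $d\le3$. Total variation is one of their motivating examples, but their theorems require several derivatives of $\varphi$ and do not cover it. There is a real obstruction here. Near $f=g$, the problem is that of estimating an $L_1$ norm, and in the white noise model the rate for this is only $N^{-\beta/(2\beta+d)}$, up to logarithms (Lepski, Nemirovski and Spokoiny, 1999).

Typically, however, the graphs of $f$ and $g$ cross at an angle. The standard approach is then to fit a classifier and evaluate it on fresh data. The bias is the excess risk of the classifier, which is of order $N^{-2\beta/(2\beta+d)}$ (Audibert and Tsybakov, 2007), so this argument needs $\beta>d/2$. Root-$N$ results for the Bayes error and for the closely related value of an optimal treatment rule, under sufficient regularity, appear in Luedtke and van der Laan (2016), Noshad, Xu and Hero (2019) and Chen, Chen and Gao (2025). Chen and Gao (2025) give minimax rates and debiased estimators for integrals over level sets and upper contour sets, again under sufficient smoothness. To our knowledge, neither the minimax rate for the Bayes error in this setting nor the smoothness needed for efficiency has been determined.

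We answer both questions, over classes modelled on those of Berrett and Samworth (2023). Theorems 1 and 2 identify the minimax exponent, which is the same for $\mathrm{TV}$ alone as for the entire curve $R$ in supremum norm. The kink in $\varphi$ has two effects. It replaces $d$ by $d+1$ in the classical exponent $4\beta/(4\beta+d)$, and it creates a new regime with exponent $\beta(\beta+1)/(2\beta+d)$. For twice differentiable densities, for instance, efficient estimation is possible up to dimension six, whereas the standard argument stops at dimension three. Corollary 3 shows that one estimator of $R$ is efficient for all divergences at once.

The proofs draw on several existing ideas. Expansion about a pilot estimator is classical. Discarding some of the frequency interactions in such an expansion is due to Kerkyacharian and Picard (1996) and Robins et al. (2008), and we estimate multilinear terms from independent subsamples as in Koltchinskii and Li (2023). Our aggregation step is a variant of the method of Lepski (1990). The lower bounds use moment matching (Lepski, Nemirovski and Spokoiny, 1999; Cai and Low, 2011) and conditioning on cell counts (Robins et al., 2009).

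Section 2 states the main results. The estimator is built in Sections 3 and 4, and Section 5 justifies calling it efficient. All proofs are in Section 6.

We use the following notation. The Euclidean norm of a vector or array is $\|\cdot\|$, and $B_x(r)$ is a closed ball. We write $u^{(j)}$ for the array of $j$th derivatives of $u$, and $\partial_e$ for differentiation along a unit vector $e$. With $\underline\beta:=\lceil\beta\rceil-1$, the $C^\beta$ norm controls the derivatives of order at most $\underline\beta$ and the $(\beta-\underline\beta)$-Hölder constant of $u^{(\underline\beta)}$. The empirical measures of the two samples are $\mathbb F$ and $\mathbb G$. Finally,
$$\ell:=\log(f/g),\qquad h_t:=tf-(1-t)g,\qquad w_t:=tf+(1-t)g,\qquad \mathbb H_t:=t\mathbb F-(1-t)\mathbb G .$$

## 2. Main results

We first define the classes of densities. Let $\vartheta=(\alpha,\beta,\gamma,\lambda,C)$, where $\alpha>0$, $\beta>1$, $\gamma\ge1$, $\lambda\in(0,1)$ and $C>0$. For $u\in C^\beta(B_x(r))$, put
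$$[u]_{x,r}:=\max_{1\le j\le\underline\beta}r^j\sup_{B_x(r)}\|u^{(j)}\|\ \vee\ r^\beta\sup_{y\ne z\in B_x(r)}\frac{\|u^{(\underline\beta)}(y)-u^{(\underline\beta)}(z)\|}{\|y-z\|^{\beta-\underline\beta}} .$$
Call $r\in(0,1]$ *admissible at $x$* if $f$ and $g$ are positive and $C^\beta$ on $B_x(r)$, and
$$[\log f]_{x,r}\vee[\log g]_{x,r}\le1,\qquad [\ell]_{x,r}\le2r\|\nabla\ell(x)\|,\qquad r^\gamma\le\|\nabla\ell(x)\|.\tag{1}$$
Every smaller radius is then admissible too. Let $r(x)$ be the supremum of the admissible radii, or zero if there are none. The class $\mathcal F_\vartheta$ consists of the pairs of densities with $\|f+g\|_\infty\le C$, $\int\|x\|^\alpha(f+g)\le C$ and
$$\int_{\{f+g>0\}}(f+g)\bigl\{(f+g)\,r(x)^d\bigr\}^{-\lambda}\,dx\le C.\tag{2}$$

With only the first requirement in (1), condition (2) would be an integrability condition of the type introduced by Berrett and Samworth (2023). The other two requirements say that the log-likelihood ratio is not flat at scale $r$. They may fail at some points, and in particular $\ell$ may have non-degenerate critical points.

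Our benchmark is the empirical error of the true Bayes classifiers,
$$R^*(t):=t\,\mathbb F(h_t\le0)+(1-t)\,\mathbb G(h_t>0).$$
This oracle estimator is unbiased for $R(t)$. Define
$$\rho_1:=\frac{4\beta}{4\beta+d+1},\qquad\rho_2:=\frac{\beta(\beta+1)}{2\beta+d},\qquad\rho^*:=\min(\lambda,\rho_1,\rho_2).$$

**Theorem 1.** *Fix $d\in\mathbb N$ and $\vartheta$.*

*(i) If $\rho^*>1/2$, then there exist $\eta\in(0,1)$ and an estimator $\hat R$ such that*
$$\sup_{(f,g)\in\mathcal F_\vartheta}\mathbb E\|\hat R-R^*\|_\infty^2=O(N^{-1-2\eta}).$$

*(ii) If $\rho^*\le1/2$, then for every $\eta>0$ there is an estimator $\hat R$ such that*
$$\sup_{(f,g)\in\mathcal F_\vartheta}\mathbb E\|\hat R-R\|_\infty^2=O(N^{-2\rho^*+\eta}).$$

*The estimators do not depend on $\alpha$ or $C$.*

The exponent cannot be improved, even at the single point $t=1/2$.

**Theorem 2.** *Fix $d,\alpha,\beta,\gamma$ and $\lambda$. If $C$ is sufficiently large, then for every $\eta>0$,*
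$$\liminf_{N\to\infty}\ N^{\min(1,\,2\rho^*+\eta)}\inf_{\tilde T}\sup_{(f,g)\in\mathcal F_\vartheta}\mathbb E\{\tilde T-\mathrm{TV}(f,g)\}^2>0,$$
*where the infimum is over all estimators.*

The condition $\rho^*>1/2$ is equivalent to
$$\lambda>\frac12\qquad\text{and}\qquad\beta>\max\Bigl\{\frac{d+1}4,\ \sqrt{\frac d2}\Bigr\}.$$
The square root is the larger term when $d\le5$. When $\rho^*\le1/2$, the theorems determine the rate only up to a factor $N^{o(1)}$. In particular, they do not decide whether efficiency is possible when $\rho^*=1/2$.

The three exponents have separate origins. The exponent $\lambda$ comes from regions that hold too few observations. The exponent $\rho_1$ arises because the second derivative of $\mathrm{TV}$ is an integral over the hypersurface $\{f=g\}$. For $\rho_2$, note that this surface can be located only to within $\delta=N^{-\beta/(2\beta+d)}$. A ripple in $f$ of wavelength $\delta$ and height $\delta^\beta$ contributes a term of order $\delta^{\beta+1}$ that depends on the phase at which the surface meets it. This term cannot be estimated, even if the ripple is known. The effect resembles the lower bounds for functionals of limited smoothness in Nemirovski (2000).

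**Example 1.** Let $f$ and $g$ be distinct normal densities. If their covariance matrices are equal, then $r(x)$ is at least a constant multiple of $1/(1+\|x\|)$. If the difference of the covariance matrices is non-singular, then $\ell$ has one critical point $x_0$, and $r(x)$ is at least a constant multiple of $\|x-x_0\|\wedge(1+\|x\|)^{-1}$. In both cases $(f,g)\in\mathcal F_\vartheta$ for all $\alpha,\beta,\gamma,\lambda$ and large $C$.

**Example 2.** Let $f$ and $g$ be distinct translates of the standard multivariate $t_\nu$ density. The critical points of $\ell$ are non-degenerate. At infinity, $\|\nabla\ell(x)\|$ is of exact order $\|x\|^{-2}$ and the higher derivatives are $O(\|x\|^{-3})$. Hence any $\alpha<\nu$ and $\lambda<\nu/(\nu+d)$ are allowed, for large $\gamma$ and $C$.

We now turn to general divergences. Let $\varphi'$ be the right derivative of $\varphi$, and let $\Gamma_\varphi$ be the image of the measure $(1+z)\varphi''(dz)$ under $z\mapsto z/(1+z)$. For an interval $I\subseteq(0,1)$, define
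$$\hat D_\varphi:=\int_I\{t\wedge(1-t)-\hat R(t)\}\,\Gamma_\varphi(dt).$$
With $Z:=g/f$, put $\psi_1:=\varphi(Z)-Z\varphi'(Z)$ and $\psi_2:=\varphi'(Z)$, and let
$$D^*_\varphi:=\int\psi_1\,d\mathbb F+\int\psi_2\,d\mathbb G,\qquad v_1:=\operatorname{Var}\psi_1(X_1),\qquad v_2:=\operatorname{Var}\psi_2(Y_1).$$
Thus $D_\varphi^*$ is the variational criterion of Nguyen, Wainwright and Jordan (2010), evaluated at its population maximiser. It has mean $D_\varphi$ and variance $v_1/m+v_2/n$.

**Corollary 3.** *Let $\rho^*>1/2$, take $\hat R$ and $\eta$ from Theorem 1(i), and fix $L\ge1$. Consider either of the following settings.*

*(a) $\Phi$ consists of the $\varphi$ with $\Gamma_\varphi((0,1))\le L$, the interval is $I=(0,1)$, and $\mathcal F=\mathcal F_\vartheta$.*

*(b) $\Phi$ consists of the $\varphi$ with $|\varphi'(z)|\le L(z\vee z^{-1})^L$ for all $z$. The interval is $I=[N^{-\eta'},1-N^{-\eta'}]$, where $\eta':=\eta/(2L+2)$. The class $\mathcal F$ consists of the pairs in $\mathcal F_\vartheta$ with $\int(f+g)e^{(2L+2+2/\eta')|\ell|}\le C$.*

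*Then*
$$\sup_{(f,g)\in\mathcal F}\mathbb E\sup_{\varphi\in\Phi}(\hat D_\varphi-D_\varphi^*)^2=o(1/N).$$
*Consequently, uniformly over $\mathcal F$ and $\Phi$,*
$$\mathbb E(\hat D_\varphi-D_\varphi)^2=\frac{v_1}m+\frac{v_2}n+o(1/N).$$
*Moreover, the Kolmogorov distance between $(\hat D_\varphi-D_\varphi)/(v_1/m+v_2/n)^{1/2}$ and the standard normal law tends to zero, uniformly over the cases with $v_1\wedge v_2\ge1/C$.*

Setting (a) contains total variation and all Bayes risks. Setting (b) adds the Kullback–Leibler, Hellinger and chi-squared divergences, at the price of a moment condition on the likelihood ratio. For these smooth divergences, the results of Berrett and Samworth (2023) need more smoothness when $d\geq 4$ but no condition on $\nabla\ell$, so neither result contains the other.

For inference, let $\hat R'$ be the difference quotient of $\hat R$ at $1/2$ with step $N^{-1/4}$. Put $\hat p_\pm:=\hat R(1/2)\pm\hat R'/2$, clipped to $[0,1]$.

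**Corollary 4.** *Let $\rho^*>1/2$ and $\alpha_0\in(0,1)$. Uniformly over $\mathcal F_\vartheta$, with probability at least $1-\alpha_0-o(1)$,*
$$\|\hat R-R\|_\infty\le\Bigl\{\frac{\log(4/\alpha_0)}{2N}\Bigr\}^{1/2}.$$
*On this event, with $I=(0,1)$, the error $|\hat D_\varphi-D_\varphi|$ is at most $\Gamma_\varphi((0,1))$ times the same bound, for all $\varphi$ with $\Gamma_\varphi$ finite. Furthermore, if $z$ is the standard normal quantile of order $1-\alpha_0/2$, then*
$$1-2\hat R(1/2)\pm z\Bigl\{\frac{\hat p_+(1-\hat p_+)}m+\frac{\hat p_-(1-\hat p_-)}n\Bigr\}^{1/2}$$
*covers $\mathrm{TV}(f,g)$ with probability tending to $1-\alpha_0$, uniformly over the pairs in $\mathcal F_\vartheta$ with $v_1\wedge v_2\ge1/C$.*

## 3. Estimating the excess risk

In this section we fix $t\in(0,1)$ and omit it from the notation. We work on one cube, where we fit a classifier and then estimate its excess risk.

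We write $a\lesssim b$ if $a\le cb$, and $a\preceq b$ if $a\le cb\log^cN$, where $c$ depends only on $d$, $\vartheta$, the tuning parameters and any constant named in the statement at hand. Also, $a\asymp b$ means $a\lesssim b\lesssim a$. An event holds *with high probability* if its complement has probability $O(N^{-a})$ for every $a$, with the same uniformity. We take $N$ large. We also take $m$ and $n$ even, since discarding an observation changes $R^*$ by $O(1/N)$.

Fix $\epsilon\in(0,\beta-1)$, and put $d_\beta:=2\beta+d$, $k_*:=1+\lceil d_\beta/\epsilon\rceil$ and $q:=k_*+2$. Let $\zeta$ be the $q$-fold convolution of the indicator of $[0,1)^d$. This B-spline is $k_*$ times continuously differentiable and is supported on $U:=[0,q]^d$. Write $U^+:=[-1,q+1]^d$. Our target is the localised oracle
$$T^*:=\int\zeta\,\mathbb 1_{\{h>0\}}\,d\mathbb H .$$

For smooth functions $v$ and $\psi$, define
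$$\mathcal D_k(v;\psi):=\frac{d^k}{dz^k}\Big|_{z=0}\int\zeta\psi\,(v+z)_+ ,$$
with the value zero if $v$ and $\nabla v$ have a common zero in $U$. For $k\ge2$ this is an integral over $\{v=0\}$; see Lemma 8.

Let $\kappa$ be an infinitely differentiable kernel supported in $B_0(1)$, with integral one and vanishing moments of orders $1,\dots,\underline\beta$. Write $\kappa_K:=K^d\kappa(K\,\cdot)$. Given an effective sample size $S\ge1$, set
$$K_0:=S^{1/d_\beta},\qquad\mathcal K:=\{2^iK_0:i\in\mathbb N_0,\ 2^iK_0\le K_0^{\beta-\epsilon}\},\qquad K_*:=\max\mathcal K .$$
For $\mathbf K=(K_1,\dots,K_k)\in\mathcal K^k$ with largest entry $\bar K$, let
$$B(\mathbf K):=\bar K^{k-2}\prod_{i=1}^kK_i^{-\beta},\qquad\omega(\mathbf K):=\bar K^{1-d}\prod_{i=1}^k(K_i/K_0)^{d_\beta}.$$
We will see that $B$ bounds the size of the term with frequencies $\mathbf K$ in the expansion of the excess risk, while $B\omega^{1/2}$ bounds the standard deviation of its estimator. We therefore keep the term exactly when $\omega\le1$.

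Halve each sample, and let $\mathbb H'$ and $\mathbb H''$ be the versions of $\mathbb H$ computed from the two halves. The pilot estimator is $\hat h:=\kappa_{K_0}*\mathbb H''$. Divide the first half of each sample, as evenly as possible, into $\lceil\log^2N\rceil$ groups of $k_*$ batches. For a group whose batches give the measures $\mathbb H^{(1)},\dots,\mathbb H^{(k_*)}$, put
$$\hat u^{(i)}_{K_0}:=\kappa_{K_0}*\mathbb H^{(i)}-\hat h,\qquad\hat u_K^{(i)}:=(\kappa_K-\kappa_{K/2})*\mathbb H^{(i)}\quad(K>K_0),$$
and compute
$$\sum_{k=2}^{k_*}\frac1{k!}\sum_{\mathbf K\in\mathcal K^k:\ \omega(\mathbf K)\le1}\mathcal D_k\Bigl(\hat h;\prod_{i=1}^k\hat u^{(i)}_{K_i}\Bigr).\tag{3}$$
Let $\hat{\mathcal E}$ be a median of (3) over the groups. Finally, let $\hat T(S)$ be the average of
$$\int\zeta\,\mathbb 1_{\{\hat h>0\}}\,d\mathbb H'+\hat{\mathcal E}$$
and the same quantity with the two halves interchanged. Write
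$$\rho_0:=\min\Bigl\{\rho_1,\ \rho_2,\ \frac12+\frac\beta{2d_\beta}\Bigr\}.$$

**Proposition 5.** *Let $f$ and $g$ be densities, and put $\pi:=\int_{U^+}w$ and $A:=\sup_U|h|>0$. Suppose that, for some constant $C_0$ and unit vector $e$,*
$$\sup_{U^+}w\le C_0\pi,\qquad\|h\|_{C^\beta(U^+)}\le C_0A,\qquad\inf_U|h|\vee\inf_U\partial_eh\ge A/C_0.\tag{4}$$
*If $S\ge N^\epsilon/2$ and $S\asymp NA^2/\pi$, then with high probability*
$$|\hat T(S)-T^*|\preceq A\,S^{\epsilon-\rho_0}.$$

## 4. Aggregation over scales

Condition (4) holds after rescaling any cube that is small compared with $r(x)$. Since $r(x)$ is unknown, we compute estimates at all scales and reconcile them.

Fix $\rho\in(0,\rho_0\wedge\lambda)$ such that
$$\tau:=(\gamma+1)(2\rho-1)_+\le d(\lambda-\rho)/2,\tag{5}$$
and take $\epsilon<\rho_0-\rho$. Let $J$ be the least integer with $2^{Jd}\ge N$. For $0\le j\le J$, a *cube of level $j$* is a set $Q=2^{-j}(z+U)$ with $z\in\mathbb Z^d$. We put
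$$Q^+:=2^{-j}(z+U^+),\qquad\zeta_Q:=\zeta(2^j\cdot-z),\qquad T_Q^*:=\int\zeta_Q\mathbb 1_{\{h>0\}}\,d\mathbb H.$$
The functions $\zeta_Q$ of each level sum to one. The refinement equation for B-splines gives
$$\zeta_P=\sum_Qa_{PQ}\zeta_Q,\qquad a_{PQ}\ge0,\qquad\sum_Pa_{PQ}=1,$$
where $P$ has level $j$ and $Q$ has level $j+1$. If $a_{PQ}>0$, we call $P$ a *parent* of $Q$; in that case $Q^+\subseteq P^+$.

For each cube $Q$, transform the data by $x\mapsto2^jx-z$, and from the transformed data compute
$$\hat\pi_Q:=\{t\mathbb F+(1-t)\mathbb G\}(U^+),\qquad\hat A_Q:=\sup_U|\kappa_{\log N}*\mathbb H|,\qquad\hat S_Q:=N\hat A_Q^2/\hat\pi_Q .$$
If $N\hat\pi_Q\le N^\epsilon$ or $\hat S_Q\le N^\epsilon$, set $\hat T_Q:=0$. Otherwise set $\hat T_Q:=\hat T(S)$, where $S$ is the largest power of two not exceeding $\hat S_Q$. Attach to $Q$ the tolerance
$$b_Q:=N^{\epsilon-\rho}\,\hat\pi_Q^{1-\rho}\,2^{j\tau}.$$

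At level $J$, let $\tilde T_Q:=\hat T_Q$. Then, moving to coarser levels, let $\tilde T_P$ be the point nearest to $\hat T_P$ in the interval
$$\Bigl[\sum_Qa_{PQ}(\tilde T_Q-b_Q),\ \sum_Qa_{PQ}(\tilde T_Q+b_Q)\Bigr].\tag{6}$$
Define $\hat R(t):=t-\sum_Q\tilde T_Q$, clipped to $[0,1]$, where the sum is over level zero. Only finitely many terms are non-zero.

We do this for every $t\in(0,1)$ that is a multiple of $1/\lceil N^{2/\gamma'}\rceil$, where $\gamma':=1\wedge\{d\lambda/(\gamma+1)\}$. At any other $t\in[0,1]$, we use the value at a nearest such point.

**Proposition 6.** *Uniformly over $\mathcal F_\vartheta$, we have $\mathbb E\|\hat R-R^*\|_\infty^2\preceq N^{2\epsilon-2\rho}$.*

The projection onto (6) never harms an estimate at a scale where (4) holds. At any other scale, it limits the damage to the tolerances of the next finer level.

## 5. A local asymptotic minimax lower bound

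Fix $(f,g)\in\mathcal F_\vartheta$. The set $\{r>0\}$ consists of the points near which $f$ and $g$ are positive and $C^\beta$ and at which $\nabla\ell\ne0$. It is open, and by (2) it has full probability under both densities. Let $\mathcal A$ be the space of pairs $a=(a_1,a_2)$ of infinitely differentiable functions, compactly supported in this set, with $\int a_1f=\int a_2g=0$. Put $f_a:=f(1+m^{-1/2}a_1)$ and $g_a:=g(1+n^{-1/2}a_2)$.

**Theorem 7.** *Suppose that $v_1,v_2\in(0,\infty)$, and that $N\to\infty$ with $m/(m+n)$ convergent. Then every sequence of estimators $\tilde D$ satisfies*
$$\sup_{\mathcal A_0}\ \liminf_{N\to\infty}\ \max_{a\in\mathcal A_0}\ \frac{\mathbb E_{f_a,g_a}\{\tilde D-D_\varphi(f_a,g_a)\}^2}{v_1/m+v_2/n}\ge1,$$
*where $\mathcal A_0$ ranges over the finite subsets of $\mathcal A$. In the settings of Corollary 3, $\hat D_\varphi$ attains equality.*

## 6. Proofs

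Let $\mathbb H^\circ$ be a version of $\mathbb H$ computed from at least $N/\log^3N$ observations of each sample. For a fixed bounded function $\psi$, Bernstein's inequality gives, with high probability,
$$\Bigl|\int\psi\,d\mathbb H^\circ-\int\psi h\Bigr|\preceq\Bigl(\frac1N\int\psi^2w\Bigr)^{1/2}+\frac{\|\psi\|_\infty}N.\tag{7}$$
The same bound holds with $t\mathbb F+(1-t)\mathbb G$ and $w$ in place of $\mathbb H^\circ$ and $h$. Suppose that $w\lesssim\pi$ on $U^+$ and $1\le K\le N$. Applying (7) on a net of polynomial size shows that, for fixed $j\ge0$, with high probability
$$\sup_U\bigl\|(\kappa_K*\mathbb H^\circ-\kappa_K*h)^{(j)}\bigr\|\preceq K^j\bigl\{(\pi K^d/N)^{1/2}+K^d/N\bigr\}.\tag{8}$$

### 6.1. Proof of Proposition 5 on the local estimator

The estimator and its target are positively homogeneous in the signed measures, so we may divide these measures and $h$ by $A$. Since $A\le\sup_Uw\lesssim\pi$, the quantities $\pi/N$ and $1/N$ that govern the two terms of (7) and (8) become $\pi/(NA^2)\asymp1/S$ and $1/(NA)\lesssim1/S$. Note also that $S\lesssim N$. By symmetry, it suffices to treat one of the two terms averaged in $\hat T(S)$, with $\mathbb H'$ in place of $\mathbb H$ in the target.

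*The pilot.* Put $\delta:=K_0^{-\beta}=(K_0^d/S)^{1/2}$. Let $u_K$ be the conditional mean of $\hat u_K^{(i)}$ given $\hat h$, so that
$$u:=\sum_{K\in\mathcal K}u_K=\kappa_{K_*}*h-\hat h.$$
By (8) for $K=K_0$, and by the vanishing moments for $K>K_0$, we have with high probability
$$\sup_U\|u_K^{(j)}\|\preceq K^{j-\beta}\qquad(K\in\mathcal K,\ 0\le j\le k_*+1).\tag{9}$$
We condition on a pilot for which (9) holds. On $U$ we then have $|\hat h-h|\preceq\delta$ and $\|\nabla\hat h-\nabla h\|=o(1)$, because $K_0$ exceeds a fixed positive power of $N$. Moreover, $\|\hat h^{(j)}\|\lesssim K_0^{j-1}$ for $1\le j\le k_*+1$.

If $\inf_U|h|\ge1/C_0$, then $\hat h$ and $h$ have the same strict sign on $U$ and the error is zero. So suppose that $\partial_eh\ge1/C_0$ on $U$. Then $\partial_e\hat h\gtrsim1$, and the set $\{x\in U:|\hat h(x)|\le y\}$ has volume $\lesssim y$.

*Reduction to the excess risk.* Define $\mathcal E(v):=\int\zeta\,(v_+-v\mathbb 1_{\{\hat h>0\}})$. The error to be bounded is
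$$\int\zeta\bigl(\mathbb 1_{\{\hat h>0\}}-\mathbb 1_{\{h>0\}}\bigr)(d\mathbb H'-h\,dx)+\hat{\mathcal E}-\mathcal E(h).$$
By (7), with high probability the integral is $\preceq(\delta/S)^{1/2}+1/S\lesssim S^{-\rho_0}$ in absolute value.

The integrand of $\mathcal E(v)$ is 1-Lipschitz in $v$. It vanishes for both $v=h$ and $v=\hat h+u$ outside a set of volume $\preceq\delta$. Hence
$$|\mathcal E(h)-\mathcal E(\hat h+u)|\preceq\delta K_*^{-\beta}\lesssim S^{\epsilon-\rho_2}.$$

For $z\in[0,1]$, the function $\hat h+zu$ is a convex combination of $\hat h$ and $\kappa_{K_*}*h$, so Lemma 8 applies to it with $K=K_*$. By (9), $\|u^{(j)}\|\preceq K_*^j\delta$. The function $z\mapsto\mathcal E(\hat h+zu)$ and its first derivative vanish at zero. Taylor's theorem therefore gives
$$\Bigl|\mathcal E(\hat h+u)-\sum_{k=2}^{k_*}\frac1{k!}\sum_{\mathbf K\in\mathcal K^k}\mathcal D_k\Bigl(\hat h;\prod_{i=1}^ku_{K_i}\Bigr)\Bigr|\preceq(K_*\delta)^{k_*-1}\le\frac1S.\tag{10}$$

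*Bias and variance of one term.* Fix $\mathbf K$, ordered without loss of generality so that $K_1\ge\dots\ge K_k$. By Lemma 8 and the Leibniz rule, the corresponding term of (3) is a sum of boundedly many expressions
$$B(\mathbf K)\int c(x)\prod_{i=1}^k\xi_i(x)\,\sigma(dx),\qquad\xi_i:=K_i^{\beta-j_i}\,\partial_e^{j_i}\hat u^{(i)}_{K_i}.$$
Here $|c|\lesssim1$, both $c$ and $\sigma$ are fixed given the pilot, and the $\xi_i$ are independent. The mean of the term is the corresponding term in (10). By (9), $|\mathbb E\xi_i|\preceq1$, so this mean is $\preceq B(\mathbf K)$ in absolute value.

Write $M_i:=\mathbb E\xi_i(x)\,\mathbb E\xi_i(x')$, $C_i:=\operatorname{Cov}\{\xi_i(x),\xi_i(x')\}$ and $\Lambda_i:=(K_i/K_0)^{d_\beta}\ge1$. Since $\xi_i$ is a kernel estimator with a kernel supported in $B_0(2/K_i)$,
$$|C_i|\preceq\frac{K_i^{2\beta}}S\bigl(K_i^d\,\mathbb 1_{\{\|x-x'\|\le4/K_i\}}+1\bigr).$$
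Thus $|C_i|\preceq\Lambda_i$. As $\sigma(B_x(y))\lesssim y^{d-1}$, we also have $\iint|C_i|\,d\sigma\,d\sigma\preceq\Lambda_iK_i^{1-d}$. The covariance of the products $\prod_i\xi_i$ at $x$ and $x'$ is
$$\prod_i(M_i+C_i)-\prod_iM_i=\sum_i\Bigl(\prod_{l<i}M_l\Bigr)C_i\prod_{l>i}(M_l+C_l).$$
The variance of our term is therefore
$$\preceq B(\mathbf K)^2\sum_iK_i^{1-d}\prod_{l\ge i}\Lambda_l\lesssim B(\mathbf K)^2\,\omega(\mathbf K),$$
where for $i>1$ we used $\Lambda_1\ge(K_1/K_i)^{d-1}$.

*Conclusion.* Every omitted term of (10), and the standard deviation of every retained term, is thus $\preceq B(\mathbf K)\{1\wedge\omega(\mathbf K)^{1/2}\}$. By Lemma 9, this is at most $S^{-\rho_0}$. The number of terms is $\preceq1$. By Chebyshev's inequality, (3) differs from the sum in (10) by $\preceq S^{-\rho_0}$ with probability at least $3/4$. By Hoeffding's inequality, the median over the independent groups satisfies the same bound with high probability. ∎

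### 6.2. Proofs of Proposition 6 and Theorem 1

Let $c_0$ be the constant in Lemma 10. Call a cube $Q$ *good* if $Q^+\subseteq B_x(c_0r)$ for some $x$ and some $r$ admissible at $x$, and *bad* otherwise. This does not depend on $t$, and a cube with a good parent is good. Let $\mathcal B_0$ contain all cubes of level zero. For $j\ge1$, let $\mathcal B_j$ contain the cubes of level $j$ that have a bad parent. Write $p(\cdot)$ for the measure with density $f+g$.

*The tolerances are valid.* We claim that, with high probability,
$$|\hat T_Q-T_Q^*|\le b_Q\tag{11}$$
simultaneously for all grid points $t$ and all cubes that are good or have level $J$.

If $N\hat\pi_Q\le N^\epsilon$, then (11) holds because $|T_Q^*|\le\hat\pi_Q\le b_Q$. The complement of $B_0(N^{1/\alpha})$ has $p$-measure $O(1/N)$. So, with high probability, this case covers every cube with $Q^+$ outside that ball. There remain polynomially many pairs $(t,Q)$, and we may treat them one at a time. At level $J$ we have $p(Q^+)\lesssim1/N$, so the same case applies.

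Now let $Q$ be a good cube of level $j$ with $N\hat\pi_Q>N^\epsilon$, and pass to the transformed coordinates. By Lemma 10, (4) holds and
$$2^{-j(\gamma+1)}\pi\lesssim A\lesssim\pi.\tag{12}$$
By (7) and (8), with high probability $\hat\pi_Q\asymp\pi$ and $(|\hat A_Q-A|-A/2)_+\preceq(\pi/N)^{1/2}$.

If $\hat S_Q>N^\epsilon$, it follows that $\hat S_Q\asymp NA^2/\pi$. We apply Proposition 5 to each of the boundedly many possible values of $S$, and obtain
$$|\hat T_Q-T_Q^*|\preceq A\,(NA^2/\pi)^{-\rho}\lesssim N^{-\rho}\pi^{1-\rho}2^{j\tau}.$$
If instead $\hat S_Q\le N^\epsilon$, then $NA^2/\pi\lesssim N^\epsilon$. By (12), $1\lesssim N\pi\lesssim N^\epsilon2^{2j(\gamma+1)}$. Hence (7) gives
$$|T_Q^*|\preceq A+(\pi/N)^{1/2}\lesssim N^{\epsilon/2}\,N^{-\rho}\pi^{1-\rho}(N\pi)^{\rho-1/2}\lesssim N^{\epsilon(\rho\vee1/2)}N^{-\rho}\pi^{1-\rho}2^{j\tau}.$$
Since $\rho<1$, both bounds are below $b_Q$ for large $N$. This proves the claim.

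*The recursion.* Work on the event (11), and put $\Delta_Q:=|\tilde T_Q-T_Q^*|$. We have $T_P^*=\sum_Qa_{PQ}T_Q^*$. By induction from level $J$, if $P$ is good then the interval (6) contains $T_P^*$, and so $\Delta_P\le b_P$. If $P$ is bad and has level below $J$, then we still have
$$\Delta_P\le\sum_Qa_{PQ}(\Delta_Q+b_Q).$$
Since $\sum_Pa_{PQ}=1$, it follows that for $j<J$,
$$\sum_{P\in\mathcal B_j}\Delta_P\le\sum_{P\in\mathcal B_j}b_P+\sum_{Q\in\mathcal B_{j+1}}(\Delta_Q+b_Q).$$
Now $R^*(t)=t-\sum_{Q\in\mathcal B_0}T_Q^*$ lies in $[0,1]$. Writing $\hat p_Q:=(\mathbb F+\mathbb G)(Q^+)\ge\hat\pi_Q$, we conclude that at every grid point
$$|\hat R(t)-R^*(t)|\le2N^{\epsilon-\rho}\sum_{j=0}^J2^{j\tau}\sum_{Q\in\mathcal B_j}\hat p_Q^{1-\rho}.\tag{13}$$

*The second moment.* By Lemma 11(i) and the bound $p(Q^+)\lesssim2^{-jd}$,
$$\Theta_j:=\sum_{Q\in\mathcal B_j}p(Q^+)^{1-\rho}\lesssim2^{-jd(\lambda-\rho)}.$$
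If $P^+$ and $Q^+$ are disjoint, then $\mathbb E\hat p_P\hat p_Q\le p(P^+)p(Q^+)$. Each $Q^+$ meets boundedly many others of its level, and $\hat p_Q\le2$. Jensen's inequality therefore gives
$$\mathbb E\Bigl(\sum_{Q\in\mathcal B_j}\hat p_Q^{1-\rho}\Bigr)^2\lesssim\Theta_j^2+\Theta_j\lesssim2^{-2j\tau},$$
where the last step uses (5). The right-hand side of (13) thus has $L_2$ norm $\preceq N^{\epsilon-\rho}$.

*Between grid points.* Consider a grid interval contained in $[1/N,1-1/N]$. As $t$ crosses it, the set $\{h_t>0\}$ changes only where $\ell$ lies in an interval of length $\lesssim N^{-1/\gamma'}$. By Lemma 11(ii), that region has $p$-measure $\lesssim1/N$. So, with high probability, $R^*$ oscillates by $\preceq1/N$ on all such intervals.

For $t\le2/N$, we have $R^*(t)\le2/N+\mathbb G(h_{2/N}>0)$. This is $\preceq1/N$ with high probability, because $\int_{\{h_t>0\}}g\le t/(1-t)$. The case $t\ge1-2/N$ is symmetric. Since $\|\hat R-R^*\|_\infty\le1$ always, the exceptional events are negligible, and Proposition 6 follows.

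For Theorem 1(i), choose $\rho>1/2$ close enough to $1/2$ that $\rho<\rho_0\wedge\lambda$ and (5) holds, and then take $\epsilon<\rho-1/2$. For Theorem 1(ii), we have $\rho_0\wedge\lambda=\rho^*\le1/2$, so $\tau=0$. Take $\rho$ close to $\rho^*$ and $\epsilon$ small. The sets $\{h_t>0\}$ are nested, so $\mathbb E\|R^*-R\|_\infty^2\lesssim1/N$ by the Dvoretzky–Kiefer–Wolfowitz inequality. ∎

### 6.3. Proofs of Corollaries 3 and 4 on divergences and confidence sets

With $t=z/(1+z)$, we have
$$(1+z)\{t\wedge(1-t)-R^*(t)\}=z\int\bigl(\mathbb 1_{\{z\le1\}}-\mathbb 1_{\{z\le Z\}}\bigr)d\mathbb F+\int\bigl(\mathbb 1_{\{z\le Z\}}-\mathbb 1_{\{z\le1\}}\bigr)d\mathbb G.\tag{14}$$
Integrating against $\varphi''(dz)$ turns the two integrands into $\psi_1+\varphi'(1)$ and $\psi_2-\varphi'(1)$. Hence
$$D_\varphi^*=\int_{(0,1)}\{t\wedge(1-t)-R^*(t)\}\,\Gamma_\varphi(dt).$$
Taking expectations gives the same formula for $D_\varphi$ in terms of $R$. The first claim of Corollary 3 in setting (a) now follows from Theorem 1(i).

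In setting (b), $\Gamma_\varphi(I)\lesssim N^{\eta'(L+1)}=N^{\eta/2}$, so the error from $I$ has $L_2$ norm $o(N^{-1/2})$. By (14), the part of $D_\varphi^*$ from outside $I$ is bounded, for all $\varphi\in\Phi$, by a constant multiple of
$$\int e^{(L+1)|\ell|}\,\mathbb 1_{\{e^{|\ell|}\ge N^{\eta'}/2\}}\,d(\mathbb F+\mathbb G).$$
By the moment condition, this has $L_2$ norm $O(1/N)$. In both settings, $\psi_1(X_1)$ and $\psi_2(Y_1)$ have uniformly bounded third absolute central moments. The remaining claims follow from the Cauchy–Schwarz inequality and the Berry–Esseen theorem.

For Corollary 4, the inequality of Massart (1990) gives $\mathbb P(\|R^*-R\|_\infty>yN^{-1/2})\le4e^{-2y^2}$. Together with Theorem 1(i), this yields the band. For total variation, $v_1=p_+(1-p_+)$ and $v_2=p_-(1-p_-)$, where $p_+:=\int_{\{f\le g\}}f$ and $p_-:=\int_{\{f>g\}}g$. By Lemma 11(ii),
$$R'(t)=\int_{\{h_t\le0\}}f-\int_{\{h_t>0\}}g,$$
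and this is Hölder continuous near $1/2$, uniformly over $\mathcal F_\vartheta$. Since $p_\pm=R(1/2)\pm R'(1/2)/2$, the estimators $\hat p_\pm$ are uniformly consistent. Corollary 3 completes the proof. ∎

### 6.4. Proof of Theorem 2 on the minimax lower bound

By symmetry, we may assume that $m=N$. Let $g_0$ be a product of $d$ copies of an even, infinitely differentiable density that is positive exactly on $(-3,3)$, constant on $[-2,2]$, and proportional to $e^{-1/(3-|y|)}$ near $\pm3$. Put
$$f^{\theta}(x):=g_0(x)(1+\theta x_1/6).$$
For $1/2\le|\theta|\le1$, the pair $(f^\theta,g_0)$ has $r(x)\gtrsim\operatorname{dist}(x,\partial[-3,3]^d)^2$ on $(-3,3)^d$. It therefore lies in $\mathcal F_\vartheta$ for large $C$. This remains true if we add to $f^\theta$ a function with integral zero that is supported in $[-2,2]^d$, bounded in $C^\beta$ and small in $C^1$.

Let $\mathcal R$ be the square root of the minimax risk. Since $\mathrm{TV}(f^\theta,g_0)$ is proportional to $|\theta|$, Le Cam's two-point method with $\theta=1$ and $\theta=1-N^{-1/2}$ gives $\mathcal R\gtrsim N^{-1/2}$. Consequently, whenever Lemma 12 applies, it gives $\mathcal R\gtrsim\Delta$.

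We obtain priors as follows. Let $G$ be an even continuous function on a symmetric compact subset of $[-1,1]$, and suppose that it does not coincide there with a polynomial. For each $k$, the Hahn–Banach theorem gives a signed measure on this set that annihilates the polynomials of degree below $k$ but not $G$. Symmetrise it and normalise its Jordan components. This gives symmetric laws $\mu_0,\mu_1$ whose moments of order below $k$ agree and with $\int G\,d\mu_0\ne\int G\,d\mu_1$. Below, $\epsilon\in(0,1)$ is arbitrary.

*The exponent $\lambda$.* Put $\pi:=N^{-1-\epsilon}$ and $M:=\lfloor\pi^{\lambda-1}\rfloor$. Take $1-M\pi$ times the pair $(f^1,g_0)$, and add the $M$ pairs
$$(f^{\theta_j},g_0)\bigl(\pi^{-1/d}(x-x^{(j)})\bigr),\qquad 1/2\le|\theta_j|\le1.$$
Choose the centres $x^{(j)}$ in a fixed bounded set so that all the supports are disjoint. Each added density has mass $\pi$, and each added pair contributes $O(\pi^{1-\lambda})$ to (2). The resulting pair is therefore in $\mathcal F_\vartheta$ for large $C$.

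Its total variation distance is a constant plus a fixed multiple of $\pi\sum_j|\theta_j|$. Use the priors for $G(\theta)=|\theta|$ on $\{1/2\le|\theta|\le1\}$, with $k>2/\epsilon$. Lemma 12 applies with $a=1/2$, $\Lambda\le N^{-\epsilon}$ and $M\le N^2$. Thus $\mathcal R\gtrsim M\pi\asymp N^{-\lambda(1+\epsilon)}$.

This settles the case $d=1$, where $\rho_1\wedge\rho_2>1/2$. From now on let $d\ge2$.

*Perturbing the decision boundary.* Let $\chi:\mathbb R\to[0,1]$ be smooth and even, supported in $(-1,1)$ and equal to one on $[-1/2,1/2]$. Let $\psi$ be a non-zero smooth function, compactly supported in $(0,1)^{d-1}$, with $\int\psi=0$ and $|\psi|\le1$. Let $1/s$ be a large integer, and put $\delta:=s^\beta$. Tile $[0,1]^{d-1}$ by $M:=s^{1-d}$ cubes with lower corners $x_j'$. For $x=(x_1,x')$ and $\iota\in\{0,1\}$, with $c:=g_0(0)/6$, define
$$\bar f(x):=f^1(x)+c\,\iota\,\delta^\beta\sin(x_1/\delta)\prod_{i=1}^d\chi(x_i/2),\qquad\xi_j(x):=c\,\delta\,\chi\Bigl(\frac{x_1}s\Bigr)\psi\Bigl(\frac{x'-x_j'}s\Bigr).$$
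Let $f_\theta:=\bar f+\sum_j\theta_j\xi_j$ for $\theta\in[-1,1]^M$. The function $f_\theta-f^1$ has integral zero and is bounded in $C^\beta$. It is $o(1)$ in $C^1$ as $s\to0$, because $\beta>1$. Hence $(f_\theta,g_0)\in\mathcal F_\vartheta$. In Lemma 12 we may take $\Lambda\asymp Ns^{d_\beta}$.

Put $H(y):=y+\iota\delta^\beta\sin(y/\delta)$. For $|x_1|\le s$ and $x'$ in the $j$th tile,
$$f_\theta-g_0=c\{H(x_1)-b\,\chi(x_1/s)\},\qquad b:=-\theta_j\delta\,\psi\bigl((x'-x_j')/s\bigr).$$
Since $|b|\le\delta=o(s)$, the only sign change is at $x_1=H^{-1}(b)$, in the region where $\chi(x_1/s)=1$. Differentiating in $b$ shows that
$$\int\bigl[\{H(x_1)-b\chi(x_1/s)\}_+-H(x_1)_+\bigr]dx_1=-bs\int_0^1\chi+\int_0^bH^{-1}(y)\,dy.$$
The first term on the right integrates to zero over $x'$. Moreover,
$$H^{-1}(y)=y-\iota\delta^\beta\sin(y/\delta)+O(\iota\delta^{2\beta-1}).$$
With $G(\theta):=\int\{1-\cos(\theta\psi)\}$, we deduce that
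$$\mathrm{TV}(f_\theta,g_0)-\mathrm{TV}(\bar f,g_0)=\frac cM\sum_{j=1}^M\Bigl\{\frac{\delta^2\theta_j^2}2\int\psi^2-\iota\,\delta^{\beta+1}G(\theta_j)\Bigr\}+O(\iota\delta^{2\beta}).\tag{15}$$

*The exponent $\rho_1$.* Take $\iota=0$. Let $\mu_0$ be the point mass at zero and let $\mu_1$ be uniform on $\{-1,1\}$, so that $k=2$. Then $M\Lambda^2\asymp N^2s^{4\beta+d+1}$. Lemma 12 applies when $s$ is of the order of a small constant times $N^{-2/(4\beta+d+1)}$. By (15), $\mathcal R\gtrsim\delta^2\asymp N^{-\rho_1}$.

*The exponent $\rho_2$.* Take $\iota=1$ and $s\asymp N^{-(1+\epsilon)/d_\beta}$, so that $\Lambda\asymp N^{-\epsilon}$ and $M\le N^2$. The function $G$ is not a polynomial, since none of its derivatives of positive even order vanishes at zero. Use the priors for $G$ with $k>2/\epsilon$. Their second moments agree, so the quadratic term in (15) has the same mean under both. As $\delta^{2\beta}=o(\delta^{\beta+1})$, we obtain $\mathcal R\gtrsim\delta^{\beta+1}\asymp N^{-\rho_2(1+\epsilon)}$. ∎

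### 6.5. Proof of Theorem 7 on efficiency

The experiments indexed by $\mathcal A$ are locally asymptotically normal, with squared norm $\int a_1^2f+\int a_2^2g$. The space $\mathcal A$ is dense among the pairs of centred square integrable functions.

The map $(u,v)\mapsto u\varphi(v/u)$ is locally Lipschitz on $(0,\infty)^2$, and it is differentiable unless $v/u$ lies in a countable set. By Lemma 11(ii), $Z$ has no atoms under $f$ or $g$. Dominated convergence therefore gives
$$D_\varphi(f_a,g_a)-D_\varphi(f,g)=m^{-1/2}\int\psi_1a_1f+n^{-1/2}\int\psi_2a_2g+o(N^{-1/2}).$$
After division by $(v_1/m+v_2/n)^{1/2}$, this converges to a linear functional of $a$ with norm one. The lower bound is then the local asymptotic minimax theorem (van der Vaart and Wellner, 1996, Theorem 3.11.5).

For attainment, fix $\mathcal A_0$, and take a compact neighbourhood within $\{r>0\}$ of the supports of its elements. For large $N$, some fixed radius is admissible for $(f_a,g_a)$ throughout this neighbourhood. Outside it, all sufficiently small radii that were admissible remain so. The radius function of $(f_a,g_a)$ is thus at least a constant multiple of $r(x)$. Hence these pairs lie in the class of Corollary 3 with a larger $C$. The estimator does not depend on $C$, and the variances $v_1$ and $v_2$ at $(f_a,g_a)$ converge to those at $(f,g)$. Corollary 3 now gives equality. ∎

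### 6.6. Auxiliary lemmas

**Lemma 8.** *Let $v,u,\psi$ be smooth, let $K\ge1$ and let $2\le k\le k_*+1$. Suppose that on $U$ we have $\partial_ev\gtrsim1$ and $|\partial_e^jv|\lesssim K^{j-1}$ for $1\le j\le k$. Then $z\mapsto\int\zeta(v+zu)_+$ is $C^k$ near zero, with $k$th derivative $\mathcal D_k(v;u^k)$ at zero. Moreover,*
$$\mathcal D_k(v;\psi)=\sum_{j=0}^{k-2}\int c_j\,\partial_e^j\psi\,d\sigma,\qquad|c_j|\lesssim K^{k-2-j}.$$
*Here $\sigma$ is a measure on $U\cap\{v=0\}$ with $\sigma(B_x(y))\lesssim y^{d-1}$ for all $x$ and $y>0$, and neither $\sigma$ nor the $c_j$ depend on $\psi$.*

*Proof.* Each line parallel to $e$ meets $U\cap\{v=0\}$ at most once. Let $\sigma$ be Lebesgue measure on $e^\perp$, lifted to this set. Put $v_z:=v+zu$ and $\mathcal L_z\phi:=-\partial_e(\phi/\partial_ev_z)$. Let $\Psi$ be a mollification of $y\mapsto y_+$. Integrating by parts $k-2$ times gives
$$\frac{d^k}{dz^k}\int\zeta\psi\,\Psi(v_z)=\int\zeta\psi u^k\,\Psi^{(k)}(v_z)=\int\mathcal L_z^{k-2}(\zeta\psi u^k)\,\Psi''(v_z).$$
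The function $\mathcal L_z^{k-2}(\zeta\psi u^k)$ is jointly continuous and vanishes on the boundary of $U$. Use $v_z$ as the coordinate along $e$, and let the mollification shrink. The right-hand side converges uniformly for $z$ near zero, and so
$$\frac{d^k}{dz^k}\Big|_{z=0}\int\zeta\psi\,(v+zu)_+=\int\frac{\mathcal L_0^{k-2}(\zeta\psi u^k)}{\partial_ev}\,d\sigma.$$
The right-hand side depends on $\psi$ and $u$ only through $\psi u^k$, which proves the first claim. The second follows on taking $u=1$ and expanding, since $|\partial_e^j(1/\partial_ev)|\lesssim K^j$. ∎

**Lemma 9.** *For every $k\ge2$ and $\mathbf K\in\mathcal K^k$, we have $B(\mathbf K)\{1\wedge\omega(\mathbf K)^{1/2}\}\le S^{-\rho_0}$.*

*Proof.* Write $\bar K=K_0^y$ and $\prod_i(K_i/K_0)=K_0^x$. Then $1\le y\le\beta$ and $x\le k(y-1)$. With $\theta:=(d-1)/d_\beta\in[0,1)$, the left-hand side equals $K_0^{-E}$, where
$$E=k\beta+\beta x-(k-2)y+\tfrac12d_\beta(\theta y-x)_+ .$$
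Put $s:=\beta-1$, $y_k:=k/(k-\theta)$ and $E_k:=(2+ks)y_k$. Since $E_2=d_\beta\rho_1$, we must show that
$$E\ge\min\bigl\{E_2,\ \beta(\beta+1),\ (3\beta+d)/2\bigr\}.$$
Because $d_\beta/2>\beta$, the exponent $E$ decreases in $x$ up to $x=\theta y$ and increases afterwards.

Suppose that $y\le y_k$, so that $k(y-1)\le\theta y$. Setting $x=k(y-1)$ bounds $E$ below by an affine function of $y$. Its value at $y_k$ is $E_k$. Its value at $1$ is $2+ks+(d-1)/2\ge(3\beta+d)/2$.

Suppose that $y\ge y_k$. Setting $x=\theta y$ again gives an affine lower bound, with values $E_k$ at $y_k$ and $\beta(2+\theta\beta)$ at $\beta$. If $\beta\ge y_2$, the latter is at least $\beta(2+\theta y_2)=E_2$. If $\beta<y_2$, it is at least $2\beta^2\ge\beta(\beta+1)$.

It remains to show that $E_k\ge E_2\wedge\beta(\beta+1)$. The sequence $(E_k)$ is convex, so this is clear if $E_3\ge E_2$. Otherwise $\theta>6s/(2+5s)$, which forces $s<2$. Substitute this bound on $\theta$ into
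$$E_k=2+ks+(2+ks)\frac\theta{k-\theta}.$$
We find that $E_k\ge2+5s$ for $k=3$ and $k=4$, and the same is immediate for $k\ge5$. Finally, $2+5s>(1+s)(2+s)=\beta(\beta+1)$, because $0<s<2$. ∎

**Lemma 10.** *There are constants $c_0\in(0,1)$ and $C_0$ with the following property. Let $r$ be admissible at $x$, and put $e:=\nabla\ell(x)/\|\nabla\ell(x)\|$. Then $\partial_e\ell\ge\|\nabla\ell(x)\|/2$ on $B_x(c_0r)$. Moreover, if $Q$ has level $j$ and $Q^+\subseteq B_x(c_0r)$, then for every $t\in(0,1)$ the densities transformed by $y\mapsto2^jy-z$ satisfy (4) and (12).*

*Proof.* By (1), $\|\nabla\ell-\nabla\ell(x)\|\le2c_0^{1\wedge(\beta-1)}\|\nabla\ell(x)\|$ on $B_x(c_0r)$. This gives the first claim.

Put $\theta:=2^{-j}\|\nabla\ell(x)\|$. By (1), $2^{-j(\gamma+1)}\le\theta\le2c_0$. Write $h=w\tanh u$, where $u:=\frac12\log[tf/\{(1-t)g\}]$. In the transformed coordinates, (1) shows that on $U^+$
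$$w\asymp\pi,\qquad\|w\|_{C^\beta}\lesssim\pi,\qquad\|\nabla w\|\le c_0w,\qquad\|u-u(0)\|_{C^\beta}\lesssim\theta,\qquad\partial_eu\ge\theta/4,$$
with implied constants that do not depend on $c_0$.

Let $u_0:=\inf_{U^+}|u|$. If $u_0\ge\theta$, then $|h|\asymp\pi(u_0\wedge1)$ on $U^+$ and $\|h\|_{C^\beta}\lesssim\pi(u_0\wedge1)$. If $u_0<\theta$, then $|u|\lesssim\theta$ and $\|h\|_{C^\beta}\lesssim\pi\theta$. In this case, for small $c_0$,
$$\partial_eh=w\,\partial_eu/\cosh^2u+\partial_ew\,\tanh u\gtrsim\pi\theta,$$
and so $A\asymp\pi\theta$. Both (4) and (12) follow in each case. ∎

**Lemma 11.** *Uniformly over $\mathcal F_\vartheta$:*

*(i) $\sum_{Q\in\mathcal B_j}p(Q^+)^{1-\lambda}\lesssim1$ for every $j$;*

*(ii) $p(\{\ell\in I\})\lesssim|I|^{\gamma'}$ for every interval $I$ of length $|I|$.*

*Proof.* Let $\mathcal V$ consist of the maximal half-open dyadic cubes $V$ with $c_0\sup_Vr>2\operatorname{diam}V$. These are disjoint, have diameter below one, and cover $\{r>0\}$. On each $V$, the function $f+g$ varies by a factor of at most $e^2$. By maximality, $r\lesssim\operatorname{diam}V$ on $V$. Hence (2) gives
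$$\sum_{V\in\mathcal V}p(V)^{1-\lambda}\lesssim\int(f+g)^{1-\lambda}r^{-d\lambda}\le C.$$

If $P^+$ meets $V$ and $\operatorname{diam}P^+\le\operatorname{diam}V$, then $P$ is good. So for $Q\in\mathcal B_j$, the set $Q^+$ meets only cubes $V$ of diameter $\lesssim2^{-j}$. Each such $V$ meets boundedly many sets $Q^+$ of level $j$. Part (i) follows from the subadditivity of $y\mapsto y^{1-\lambda}$.

For (ii), write $s_V:=\operatorname{diam}V$. By Lemma 10 and (1), some directional derivative of $\ell$ is $\gtrsim s_V^\gamma$ throughout $V$. Since $p(V)\lesssim s_V^d$,
$$p(V\cap\{\ell\in I\})\lesssim p(V)\Bigl(1\wedge\frac{|I|}{s_V^{\gamma+1}}\Bigr)\le p(V)\Bigl(\frac{|I|}{s_V^{\gamma+1}}\Bigr)^{\gamma'}\lesssim p(V)^{1-\lambda}|I|^{\gamma'}.$$
Summing over $V$ completes the proof. ∎

**Lemma 12.** *Let $\bar f$ and $g$ be densities, and let $B_1,\dots,B_M$ be disjoint sets with $\int_{B_j}\bar f\le\pi$. Let $\xi_j$ be supported in $B_j$, with $\int\xi_j=0$ and $|\xi_j|\le a\bar f$, where $a\le1/2$. Put $f_\theta:=\bar f+\sum_j\theta_j\xi_j$ and $\Lambda:=m\pi a^2$.*

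*Let $\mu_0,\mu_1$ be symmetric laws on $[-1,1]$ whose moments of order below $k$ agree. Suppose that $(f_\theta,g)\in\mathcal F_\vartheta$ almost surely under both $\mu_0^{\otimes M}$ and $\mu_1^{\otimes M}$, and let $\Delta$ be the distance between the two prior means of $\mathrm{TV}(f_\theta,g)$. If $32e^4M\Lambda^k\le1$, then $\mathcal R\ge\Delta/4-m^{-1/2}$.*

*Proof.* The law of the labels that record which $B_j$, if any, contains each $X_i$ does not depend on $\theta$. Given the labels, both mixtures factorise over $j$.

Suppose that $B_j$ contains $n_j$ observations. Relative to their conditional law under $\bar f$, the two mixtures have densities
$$L_i=\int\prod_{l:X_l\in B_j}\bigl\{1+\theta\,\xi_j(X_l)/\bar f(X_l)\bigr\}\,\mu_i(d\theta),\qquad i=0,1.$$
We have $\log(1+y)\ge y-y^2$ for $|y|\le1/2$, and $\mu_0$ has mean zero. Jensen's inequality thus gives $L_0\ge e^{-n_ja^2}$. Expanding the products and using orthogonality, the chi-squared divergence between the two factors is at most
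$$4e^{n_ja^2}\sum_{l\ge k}\binom{n_j}la^{2l}.$$
Now $n_j$ is binomial with success probability at most $\pi$, and $e^{a^2}\le1+2a^2\le2$. Hence
$$\mathbb E\Bigl\{e^{n_ja^2}\binom{n_j}l\Bigr\}\le e^{2\Lambda}\frac{(2m\pi)^l}{l!}.$$
As $\Lambda\le1$, the Kullback–Leibler divergence between the full mixtures is at most $4e^4M\Lambda^k\le1/8$. Their total variation distance is therefore at most $1/4$. Under one of the mixtures, any estimator is then at distance at least $\Delta/2$ from the prior mean with probability at least $3/8$.

Changing $\theta_j$ changes $\mathrm{TV}(f_\theta,g)$ by at most $a\int_{B_j}\bar f$. By the Efron–Stein inequality, its prior variance is at most $a^2\pi\le1/m$. The triangle inequality in $L_2$ completes the proof. ∎
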